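# Maximally recoverable LRCs over smaller fields, via caps of exponent close to one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct maximally recoverable local reconstruction codes of length $N$, with $h\ge3$ global parities and any constant group size, over fields of size $N^{h-2+o(1)}$. For $h=5$ and $h=7$ the exponents improve further, to $5/2$ and $9/2$. This lowers the exponent of Liu and Xing for every $h\ge 3$. For $h=3$ the field size drops from $N^{3/2}$ to $N^{1+o(1)}$, and the exponent $1$ is optimal. The main new ingredient is a construction of caps of size $q^{(1-\varepsilon)M}$ in $\mathbb F_q^M$, for suitable $q$.

## 1. Introduction

Let $1\le\delta<r$, $n>h$ and $N=nr$. An *$(N,r,h,\delta)$ maximally recoverable local reconstruction code* (MR LRC) over $\mathbb F_\ell$ is a code with a parity-check matrix

$$
\begin{pmatrix}A_1&&\\&\ddots&\\&&A_n\\ G_1&\cdots&G_n\end{pmatrix},
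\qquad A_i\in\mathbb F_\ell^{\delta\times r},\quad G_i\in\mathbb F_\ell^{h\times r},
$$

satisfying two conditions:

* any $\delta$ columns of each $A_i$ are linearly independent;
* any $n\delta+h$ columns of the whole matrix that include at least $\delta$ from each of the $n$ groups are linearly independent.

The problem is to make $\ell$ small. We consider constant $h$ and small $r$.

### Previous results

For constant $h$ and $r$, the best general bounds I know of are those of Liu and Xing [LX, Theorem 4.3]:

$$
\ell=O\big(N^{h-2+\frac1{h-1}}\big),\qquad\text{and}\qquad \ell=O(N^3)\ \text{ for } h=5 .
$$

Up to a factor $N^{o(1)}$, these also hold for $r=o(\log n/\log\log n)$. They rest on the codes of Yekhanin and Dumer [YD] and of Dumer [D]. The exponent $3/2$ for $h=3$, $\delta=1$ goes back to [GHJY].

Skew-polynomial constructions [MK, CMST, GG] give $\ell=O(\max\{r,n\})^{\min\{h,r-\delta\}}$, which is better when $r-\delta$ is small compared with $h$.

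Gopi, Guruswami and Yekhanin [GGY] proved the lower bound $\ell=\Omega_{h,\delta}(Nr^{\min\{\delta,h-2\}})$ and achieved $\ell=O(N)$ for $h=2$. For $h=3$ they achieved $N^{1+o(1)}$ in the single case $r=3$, $\delta=1$, using elliptic curves. See [BG] for a recent survey.

For ordinary codes of distance $h+1$ over a fixed alphabet, Yekhanin [Y] recently lowered the redundancy coefficient from $h-2+\frac1{h-1}$ to $h-2$. His codes are nonlinear, so they cannot be used in the reduction of [LX].

### New results

Put

$$
\gamma_5=\tfrac52,\qquad \gamma_7=\tfrac92,\qquad \gamma_h=h-2\ \text{ for all other } h\ge3 .
$$

**Theorem 1.** *For every $h\ge3$ and $\varepsilon>0$ there is a constant $C$ such that, for all $n>h$ and $1\le\delta<r$, there is an $(nr,r,h,\delta)$ MR LRC over a field of size*

$$
\ell\le \exp(Cr^{3h+4})\cdot n^{\gamma_h+\varepsilon}.
$$

*Hence $\ell\le N^{\gamma_h+o(1)}$ suffices for constant $r$, and more generally for $r\le(\log N)^{1/(3h+5)}$. For fixed $h,r,\varepsilon$, the code can be constructed deterministically in time polynomial in $N$.*

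The exponents compare as follows.

| $h$ | 3 | 4 | 5 | 6 | 7 | $h\ge8$ |
|---|---|---|---|---|---|---|
| [LX] | $3/2$ | $7/3$ | $3$ | $21/5$ | $31/6$ | $h-2+\frac1{h-1}$ |
| Theorem 1 | $1$ | $2$ | $5/2$ | $4$ | $9/2$ | $h-2$ |

Theorem 1 also beats the skew-polynomial bound whenever $r-\delta>\gamma_h$.

Together with the lower bound of [GGY], it shows that **for $h=3$ and all constant $r,\delta$, the minimum field size is $N^{1+o(1)}$**. For $h=4$, the exponent $2$ is the best that subspace direct sum systems can give [LX, Lemma 3.5].

The second theorem has weaker exponents but depends only polynomially on $r$.

**Theorem 2.** *Put $\beta_5=17/6$, $\beta_7=19/4$, and $\beta_h=h-2+\frac1{h-1}$ for all other $h\ge3$. For all $n>h$ and $1\le\delta<r$ there is an $(nr,r,h,\delta)$ MR LRC over a field of size $\ell\le r^{O_h(1)}n^{\beta_h}$.*

This extends the bounds of [LX] to all $r=N^{o(1)}$, and improves them throughout that range for $h=5$ and $h=7$.

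Theorem 1 rests on a result in finite geometry. A *cap* is a subset of $\mathbb F_q^M$ with no three distinct collinear points.

**Theorem 3.** *For every $\varepsilon\in(0,1)$ there are a positive integer $k_0$ and a set of primes of positive density with the following property. If $p$ is in this set, $q=p^f$ with $f$ odd, and $M\ge k_0q^3$, then $\mathbb F_q^M$ can be partitioned into at most $q^{\varepsilon M}$ caps. In particular, it contains a cap of size at least $q^{(1-\varepsilon)M}$.*

The classical construction gives caps of size about $q^{2M/3}$. Improvements are known [BE, EL], but I know of none whose exponent stays bounded away from $2/3$ as $q$ grows. For fixed $q>2$ the exponent is strictly less than $1$ [EG], so $q$ must depend on $\varepsilon$.

**Corollary 4.** *Over every fixed alphabet of size $a\ge 2$ there are codes of length $n$ with distance $6$ and redundancy at most $(5/2+o(1))\log_a n$, and with distance $8$ and redundancy at most $(9/2+o(1))\log_a n$.*

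The best previous coefficients valid for all alphabets were $3$ and $5$, respectively [D, Y].

### Method and credit

An MR LRC can be built from vectors of which any $h$ are linearly independent [GHJY, LX]. Yekhanin and Dumer [YD] found moment checks whose short dependencies all lie on affine lines, and they removed these dependencies with one more check.

Yekhanin [Y] replaced that last check by a Behrend-type restriction on the points. His dependencies have bounded integer coefficients, so he only has to exclude collinear triples whose ratios come from a fixed finite list of algebraic numbers. He makes those numbers real using Chebotarev's theorem. A linear code must exclude *every* ratio in $\mathbb F_q$.

We do this in two steps. First, each single ratio can be excluded. Either it satisfies a small integer polynomial, and Yekhanin's idea applies, or it behaves like an indeterminate and can be given a real value freely. Second, we combine the $q-2$ resulting colourings while losing only a constant factor in the logarithm of the number of colours. The product colouring would lose a factor $q-2$.

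The further gain for $h=5,7$ comes from cheaper checks that still force dependencies onto lines.

Throughout, $F=\mathbb F_q$, $[m]=\{1,\dots,m\}$ and $0^0=1$.

## 2. Large caps

For $\lambda\in F\setminus\{0,1\}$, a *$\lambda$-triple* is a triple of vectors $(x,y,z)$ with $x\ne y$ and $z-y=\lambda(x-y)$. A set is a cap exactly when it contains no $\lambda$-triple for any such $\lambda$.

### 2.1. A real model for every ratio

For a finite set $D\subset\mathbb Z[T]$, put

$$
E(D)=\{\,w-v-T(u-v):u,v,w\in D\,\}.
$$

An *$\eta$-model* of $\lambda$ is a pair $(D,\theta)$, with $|D|\ge2$ and $\theta\in\mathbb R\setminus\{0,1\}$, such that:

* **(M1)** evaluation at $\theta$ is injective on $D$;
* **(M2)** if $P\in E(D)$ and $P(\lambda)=0$ in $F$, then $P(\theta)=0$ in $\mathbb R$;
* **(M3)** $|\{P(\lambda):P\in E(D)\}|\le|D|^{1+\eta}$.

We use two standard facts. Let $\Omega/\mathbb Q$ be a finite Galois extension.

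* *Chebotarev's theorem.* Each conjugacy class of $\mathrm{Gal}(\Omega/\mathbb Q)$ is the Frobenius class of a set of unramified primes of positive density.
* *Dedekind's theorem.* Suppose $g\in\mathbb Z[T]$ splits in $\Omega$, and the unramified prime $p$ divides neither its leading coefficient nor its discriminant. Then the degrees of the irreducible factors of $g \bmod p$ are the cycle lengths of Frobenius on the roots of $g$.

**Lemma 5.** *For every $\eta\in(0,1)$ there are a constant $\Delta$ and a set $\mathcal P_\eta$ of primes of positive density such that the following holds. If $p\in\mathcal P_\eta$ and $f$ is odd, then every $\lambda\in\mathbb F_{p^f}\setminus\{0,1\}$ has an $\eta$-model with $|D|\le\Delta$.*

*Proof.* Let $D(d,B)$ be the set of polynomials of degree less than $d$ with coefficients in $\{0,\dots,B-1\}$. It has $B^d$ elements. Members of $E(D(d,B))$ have degree at most $d$ and coefficients of absolute value less than $2B$.

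*Choice of constants.* Fix $d=\lceil2/\eta\rceil$ and $B=4^{d+1}$, and let $E_0=E(D(d,B))$. Then

$$
|E_0|\le(4B)^{d+1}=B^{d+2}\le (B^d)^{1+\eta}. \tag{1}
$$

Let $\mathcal G$ be the finite set of nonconstant irreducible factors in $\mathbb Z[T]$ of nonzero members of $E_0$. Let $H\ge1$ bound the absolute values of their coefficients, and fix an integer $B'\ge(8H)^{1/\eta}$.

For $g\in\mathcal G$, of degree $e$ and with leading coefficient $a$, put $D_g=D(e,B')$. For $P\in E(D_g)$, let $P_e$ be its coefficient of $T^e$, and define

$$
\widetilde P=aP-P_e\,g .
$$

This polynomial has degree less than $e$ and coefficients of absolute value less than $4HB'$. For fixed $g$, the number of possible $\widetilde P$ is therefore at most

$$
(8HB')^e\le|D_g|^{1+\eta}. \tag{2}
$$

If $\widetilde P\ne0$, it is coprime to $g$ over $\mathbb Q$. In that case fix a nonzero integer $\rho_{g,P}$ in the ideal $(g,\widetilde P)$ of $\mathbb Z[T]$.

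*Choice of primes.* Let $\Omega\subset\mathbb C$ be the splitting field of $\prod_{g\in\mathcal G}g$. Take the unramified primes whose Frobenius class contains complex conjugation. Discard those that are at most $2B$, those dividing the leading coefficient or discriminant of some $g\in\mathcal G$, and those dividing some $\rho_{g,P}$. Only finitely many primes are discarded, so the remaining set $\mathcal P_\eta$ has positive density.

Let $p\in\mathcal P_\eta$, let $f$ be odd, and let $\lambda\in\mathbb F_{p^f}\setminus\{0,1\}$.

*Case 1: no nonzero member of $E_0$ vanishes at $\lambda$.* Take $D=D(d,B)$ and $\theta=B$. Then (M1) is the uniqueness of base-$B$ expansions, (M2) is immediate, and (M3) follows from (1).

*Case 2: some nonzero member of $E_0$ vanishes at $\lambda$.* Its content is less than $2B<p$, so $g(\lambda)=0$ for some $g\in\mathcal G$.

Suppose $g$ had no real root. Complex conjugation would then act on its roots in cycles of length two. So $g\bmod p$ would be a product of irreducible quadratics, and would have no root in the odd-degree extension $\mathbb F_{p^f}$. Hence $g$ has a real root $\theta$. Moreover $\theta\notin\{0,1\}$, since otherwise $g=\pm T$ or $g=\pm(T-1)$, which forces $\lambda\in\{0,1\}$.

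Take $D=D_g$. Property (M1) holds because $\theta$ has degree $e$ over $\mathbb Q$. For $P\in E(D)$ we have

$$
aP(\lambda)=\widetilde P(\lambda),\qquad aP(\theta)=\widetilde P(\theta).
$$

Since $p\nmid a$, (M3) follows from (2). Finally, suppose $P(\lambda)=0$. Then both $g$ and $\widetilde P$ vanish at $\lambda$. If $\widetilde P\neq 0$, this gives $p\mid\rho_{g,P}$, which was excluded. So $\widetilde P=0$ and $P(\theta)=0$, proving (M2).

In both cases $|D|\le\Delta:=\max\{B,B'\}^d$. ∎

Case 2 adapts the real lifts of [Y]. Progressions in the powers of $\lambda$, as in Case 1, are familiar from sums of transcendental dilates [KL].

### 2.2. Excluding one ratio

**Lemma 6.** *For every $\eta\in(0,1)$ there is a positive integer $k_0$ with the following property. Let $q=p^f$ with $p\in\mathcal P_\eta$ and $f$ odd, let $\lambda\in F\setminus\{0,1\}$, and let $k\ge k_0$. Then $F^k$ has a colouring with at most $J=\lfloor q^{3\eta k}\rfloor$ colours and no monochromatic $\lambda$-triple.*

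*Proof.* Let $(D,\theta)$ be a model from Lemma 5, and put

$$
W=\{P(\lambda):P\in E(D)\},\qquad s=\left\lfloor\frac{k\log q}{(1+\eta)\log|D|}\right\rfloor .
$$

Then $0\in W$, and $|W|^s\le q^k$ by (M3). A uniformly random linear map $F^s\to F^k$ kills a given nonzero vector with probability $q^{-k}$. By the union bound, there is a linear map $\pi:F^s\to F^k$ with $W^s\cap\ker\pi=\{0\}$.

Partition $D^s$ into classes of words that are permutations of one another. There are at most $(s+1)^{\Delta}$ classes. Since $|D|^s\ge q^{(1-\eta)k}/\Delta$ and $s\le\log_2q^k$, a largest class $\mathcal T$ satisfies

$$
|\mathcal T|\ge\frac{q^{(1-\eta)k}}{\Delta\,(1+\log_2q^k)^{\Delta}}\ge q^{(1-2\eta)k}.
$$

The last inequality holds once $q^k$ is large in terms of $\eta$. Since $q\ge2$, it holds for $k\ge k_0(\eta)$.

Define $\varphi:\mathcal T\to F^k$ by $\varphi(u)=\pi(u(\lambda))$, with evaluation taken coordinatewise. We claim that

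$$
\varphi(w)-\varphi(v)=\lambda\big(\varphi(u)-\varphi(v)\big)\quad\Longrightarrow\quad u=v=w. \tag{3}
$$

Indeed, the value at $\lambda$ of $w-v-T(u-v)\in E(D)^s$ lies in $W^s\cap\ker\pi$, so it is zero. By (M2),

$$
w(\theta)=\theta\,u(\theta)+(1-\theta)\,v(\theta)\quad\text{in }\mathbb R^s .
$$

We now use Behrend's sphere argument [B]. The last equation gives

$$
\|w(\theta)\|^2=\theta\|u(\theta)\|^2+(1-\theta)\|v(\theta)\|^2-\theta(1-\theta)\|u(\theta)-v(\theta)\|^2 .
$$

The vectors $u(\theta),v(\theta),w(\theta)$ are permutations of one another, so they have equal norms. As $\theta\notin\{0,1\}$, we get $u(\theta)=v(\theta)=w(\theta)$. Now (M1) proves (3).

Taking $u=v$ in (3) shows that $\varphi$ is injective. Thus $S=\varphi(\mathcal T)$ has density at least $q^{-2\eta k}$ in $F^k$. By (3), neither $S$ nor any translate of $S$ contains a $\lambda$-triple.

Choose $J$ independent uniformly random translates of $S$. The expected number of uncovered points is at most $q^k\exp(-Jq^{-2\eta k})$, which is less than $1$ after enlarging $k_0(\eta)$. So some $J$ translates cover $F^k$. Colour each point by the first translate that contains it. ∎

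### 2.3. Excluding all ratios at once

We place blocks of coordinates on a planar grid and add up shifted copies of the colourings from Lemma 6. The shifts lie on a parabola, so each of them is extremal in some direction.

*Proof of Theorem 3.* Put $\eta=\varepsilon/24$, and take $\mathcal P_\eta$ and $k_0$ as above. Let $k=\lceil M/q^3\rceil$, so that $k\ge k_0$ and $M\le kq^3\le2M$. It suffices to colour $F^{kq^3}$ with at most $q^{\varepsilon M}$ colours so that every colour class is a cap. We then restrict the colouring to a subspace of dimension $M$.

List $F\setminus\{0,1\}$ as $\lambda_1,\dots,\lambda_{q-2}$. By Lemma 6 there are colourings $\chi_j:F^k\to\mathbb Z/J\mathbb Z$ such that $\chi_j$ has no monochromatic $\lambda_j$-triple. Put

$$
I=[q]\times[q^2],\qquad I^+=[2q]\times[2q^2],\qquad e_j=(j,j^2).
$$

Write $x\in F^{kq^3}$ as $(x_u)_{u\in I}$ with $x_u\in F^k$, and set $x_u=0$ for $u\in\mathbb Z^2\setminus I$. Give $x$ the colour $(\Xi_v(x))_{v\in I^+}$, where

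$$
\Xi_v(x)=\sum_{i=1}^{q-2}\chi_i\big(x_{v-e_i}\big)\in\mathbb Z/J\mathbb Z .
$$

The number of colours is at most $J^{4q^3}\le q^{12\eta kq^3}\le q^{\varepsilon M}$.

Suppose that $(x,y,z)$ is a monochromatic $\lambda_j$-triple. The set $U=\{u:x_u\ne y_u\}$ is a nonempty subset of $I$. For $u\notin U$ we have $x_u=y_u=z_u$. For $u\in U$, the triple $(x_u,y_u,z_u)$ is a $\lambda_j$-triple.

The linear function $\psi(a,b)=b-2ja$ satisfies

$$
\psi(e_i)-\psi(e_j)=(i-j)^2 .
$$

Choose $u\in U$ minimizing $\psi$, and let $v=u+e_j\in I^+$. For every $i\ne j$,

$$
\psi(v-e_i)=\psi(u)-(i-j)^2<\psi(u),
$$

so $v-e_i\notin U$. Hence each term with $i\ne j$ takes the same value in $\Xi_v(x)$, $\Xi_v(y)$ and $\Xi_v(z)$. These three sums are equal, so

$$
\chi_j(x_u)=\chi_j(y_u)=\chi_j(z_u).
$$

This contradicts the choice of $\chi_j$. ∎

## 3. Checks that force dependencies onto lines

Fix $h\ge3$. A *dependency* of a map $\Phi:F^M\to F^m$ is a relation

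$$
\sum_{i=1}^wc_i\Phi(x_i)=0
$$

in which $1\le w\le h$, the points $x_i$ are distinct, and all $c_i\in F$ are nonzero.

Put $\kappa_5=3$, $\kappa_7=4$, and $\kappa_h=h-1$ for all other $h$. Thus $\beta_h=\gamma_h+1/\kappa_h$.

**Proposition 7.** *Suppose $F$ has characteristic greater than $h$. For every $M\ge1$ there is an explicit map $\Phi:F^M\to F^m$, with $m\le\gamma_hM+O_h(1)$, such that every dependency has the form*

$$
x_i=a+t_ib\quad(b\ne0,\ t_i\in F),\qquad \sum_ic_it_i^j=0\quad(0\le j<\kappa_h). \tag{4}
$$

*In particular, every dependency consists of at least three collinear points.*

The last sentence follows from (4), because the Vandermonde determinant gives $w>\kappa_h\ge2$. In the proof we may increase $M$ by $O_h(1)$ and afterwards restrict $\Phi$ to a subspace. We identify $F^M$ with $K=\mathbb F_{q^M}$.

### 3.1. The case $h\notin\{5,7\}$

This case is the affine-line theorem of Yekhanin and Dumer [YD]. We include its proof.

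Assume that $M$ has no prime factor less than or equal to $(h-2)!$, and take

$$
\Phi(x)=(1,x,\dots,x^{h-2})\in F\times K^{h-2}.
$$

By Vandermonde, a dependency has $w=h$. Put $t_i=(x_i-x_1)/(x_2-x_1)\in K$. The binomial theorem gives $\sum_ic_it_i^j=0$ for $0\le j\le h-2$. So $(t_3,\dots,t_h)$ solves the system

$$
c_2+\sum_{i=3}^hc_iY_i^j=0\qquad(1\le j\le h-2),
$$

whose coefficients lie in $F$.

The Jacobian determinant of this system is

$$
(h-2)!\prod_{i\ge3}c_i\prod_{3\le i<i'}(Y_{i'}-Y_i).
$$

Every solution with distinct coordinates is therefore isolated. By Bézout's inequality there are at most $(h-2)!$ such solutions.

The coordinatewise $q$-th power map permutes these solutions. The orbit of $(t_3,\dots,t_h)$ has length at most $(h-2)!$, and its length divides $M$. So the length is $1$, and all $t_i$ lie in $F$. This proves (4).

### 3.2. Two lemmas on quadratic polynomials

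Weighted points $(x_i,c_i)$ *annihilate degree $e$* if $\sum_ic_iP(x_i)=0$ for every polynomial $P$ on $F^M$ of total degree at most $e$.

The next lemma is a form of the rank bound for codes of symmetric bilinear forms; compare [S]. Its redundancy for $h=5$ matches that of the distance-six codes in [D].

**Lemma 8.** *Let $h=2s+1$ and $M=2u$. Define*

$$
\Psi(x)=\big(1,\;x,\;x^{1+q^u},\;x^{1+q^{u+1}},\dots,x^{1+q^{u+s-1}}\big)\in F\times K\times\mathbb F_{q^u}\times K^{s-1}.
$$

*The target has dimension $1+hM/2$ over $F$, and every dependency of $\Psi$ annihilates degree $2$.*

*Proof.* The element $x^{1+q^u}$ lies in $\mathbb F_{q^u}$, which gives the dimension.

Given a dependency, equip $K^w$ with the nondegenerate symmetric form $\langle y,z\rangle=\sum_ic_iy_iz_i$. Let $\sigma$ be the automorphism $x\mapsto x^q$ of $K$, and for integers $a,j$ put

$$
v_a=(\sigma^ax_i)_{i\le w},\qquad \xi_j=\langle v_0,v_{u+j}\rangle .
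$$

Since $c_i\in F$, we have $\langle v_{a+e},v_{b+e}\rangle=\sigma^e\langle v_a,v_b\rangle$. Since also $v_{2u}=v_0$, it follows that $\sigma^{u+j}\xi_{-j}=\xi_j$. The dependency says that $\xi_0=\dots=\xi_{s-1}=0$.

Suppose some $\xi_j$ is nonzero, and let $k$ be the least nonnegative integer with $\xi_k\ne0$. Then $k\ge s$, and $\xi_j=0$ for $|j|<k$. The matrix

$$
\big(\langle v_a,v_{u+k+b}\rangle\big)_{0\le a,b<2k}=\big(\sigma^a\xi_{k+b-a}\big)_{0\le a,b<2k}
$$

is upper triangular with nonzero diagonal. Its rank is $2k\ge h-1\ge w-1$.

On the other hand, the first two components of $\Psi$ show that the all-ones vector $\mathbf 1$ and all the $v_a$ lie in $\mathbf 1^\perp$. This space has dimension $w-1$, and $\mathbf 1$ lies in the radical of the form restricted to it. So the matrix has rank at most $w-2$, a contradiction.

Thus all $\xi_j$ vanish, and hence so do all $\langle v_a,v_b\rangle$. The form therefore vanishes on the $K$-span of $\mathbf 1$ and the $v_a$.

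Every affine function $\phi:K\to F$ has the form $\phi(x)=\alpha_0+\mathrm{Tr}_{K/F}(\alpha x)$, so the vector $(\phi(x_i))_i$ lies in this span. Products of two affine functions span the polynomials of degree at most $2$, and the lemma follows. ∎

**Lemma 9.** *Suppose $w\ge1$ distinct points with nonzero weights annihilate degree $2$. Then their affine span has dimension at most $\lfloor w/2\rfloor-1$, and $w\ge4$.*

*Proof.* Let $e$ be the dimension of the affine span. The vectors $(\phi(x_i))_i$, for affine functions $\phi$, form a subspace of $F^w$ of dimension $e+1$. This subspace is totally isotropic for the nondegenerate form $\sum_ic_iy_iz_i$, so $2(e+1)\le w$.

Since $\sum_ic_i=0$, we have $w\ge2$. Hence $e\ge1$ and $w\ge4$. ∎

### 3.3. The case $h=5$

Assume $M$ is even and take $\Phi=\Psi$, so that $m=1+5M/2$. By Lemmas 8 and 9, every dependency lies on a line and annihilates degree $2$. This is (4) with $\kappa_5=3$.

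### 3.4. The case $h=7$

Assume $6\mid M$. Fix an injective $F$-linear map $\iota:F^M\to\mathbb F_{q^{M+1}}$ and take

$$
\Phi(x)=\big(\Psi(x),\ \iota(x)^3\big),\qquad m=2+9M/2 .
$$

By Lemmas 8 and 9, a dependency annihilates degree $2$ and spans a line or a plane.

Suppose it spans a plane. Write $x_i=a+t_ib+t_i'b'$, with $b,b'$ linearly independent and $t_i,t_i'\in F$. Expand the last component of $\Phi$. The terms of degree at most $2$ in $(t_i,t_i')$ sum to zero, leaving

$$
\sum_{j=0}^3\binom3j\tau_j\,\zeta^j=0,
\qquad\text{where}\quad \tau_j=\sum_ic_it_i^j(t_i')^{3-j}\in F,\quad \zeta=\frac{\iota(b)}{\iota(b')}\notin F .
$$

The degree of $\zeta$ over $F$ exceeds $1$ and divides $M+1$, which is coprime to $6$. So this degree is at least $5$. As the characteristic is not $3$, all $\tau_j$ vanish. The dependency therefore annihilates degree $3$.

Choose a line in the plane containing the largest possible number $\nu\ge2$ of the points. Let $\phi$ be an affine function on the plane whose zero set is this line. There are $w-\nu$ points off the line, and $1\le w-\nu\le5$. With the nonzero weights $c_i\phi(x_i)$, these points annihilate degree $2$.

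By Lemma 9 they are collinear, and $w-\nu\ge4$. Maximality then gives $\nu\ge4$. So $w\ge8$, a contradiction.

Thus the dependency lies on a line, say $x_i=a+t_ib$. The last component of $\Phi$ now gives $\big(\sum_ic_it_i^3\big)\,\iota(b)^3=0$. This proves (4) with $\kappa_7=4$ and completes the proof of Proposition 7. ∎

## 4. Vectors of which any $h$ are independent

A list of vectors is *$h$-independent* if any $h$ or fewer of them are linearly independent over $F$.

**Proposition 10.** *For every $h\ge3$ and $\varepsilon>0$ there are a constant $C$ and infinitely many primes $p$ with the following property. If $q=p^f$ with $f$ odd, then for every $n\ge2$ there are $n$ vectors in $\mathbb F_q^m$ that are $h$-independent, where*

$$
q^m\le q^{Cq^3}\,n^{\gamma_h+\varepsilon}.
$$

*Proof.* Choose $\varepsilon'\in(0,1)$ with $\gamma_h/(1-\varepsilon')\le\gamma_h+\varepsilon$. Apply Theorem 3 with $\varepsilon'$, and take any prime $p>h$ in the resulting set. For $M_0=k_0q^3$ we obtain a cap $X_0\subset F^{M_0}$ of size at least $q^{(1-\varepsilon')M_0}$.

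Cartesian powers of $X_0$ are caps. Indeed, a $\lambda$-triple $(x,y,z)$ projects to a $\lambda$-triple in any factor in which $x$ and $y$ differ.

Let $M$ be the least multiple of $M_0$ with $q^{(1-\varepsilon')M}\ge n$. Then $F^M$ contains a cap $X$ of size $n$, and $q^M\le q^{M_0}n^{1/(1-\varepsilon')}$.

By Proposition 7, no dependency of $\Phi$ is supported on $X$. So the vectors $\Phi(x)$, $x\in X$, are $h$-independent. The stated bound follows from $m\le\gamma_hM+O_h(1)$. ∎

For Theorem 2 we remove collinear dependencies with norm forms, as in [YD]. Staggering the coordinates lets norms of different degrees share the same checks.

**Proposition 11.** *Suppose $F$ has characteristic greater than $h$. For every $M\ge 1$ there are $q^M$ vectors in $F^m$ that are $h$-independent, with $m\le\beta_hM+O_h(1)$.*

*Proof.* Write $\kappa=\kappa_h$. Let $\mathcal N_j:F^j\to F$ be the norm form of $\mathbb F_{q^j}/F$ in some basis. It is homogeneous of degree $j$ and vanishes only at $0$.

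Extend each $x\in F^M$ by zeros to all integer positions. Let $x[l,j]\in F^j$ consist of the $j$ consecutive coordinates ending at position $\kappa l-hj$. Define

$$
\Theta_l(x)=\sum_{j=\kappa}^{h-1}\mathcal N_j\big(x[l,j]\big),\qquad 1\le l\le\left\lceil\frac{M+h^2}{\kappa}\right\rceil .
$$

The map $(\Phi,\Theta)$ has at most $\beta_hM+O_h(1)$ coordinates. We show that it has no dependency.

Any dependency has the form (4). Let $e$ be the least exponent with $\tau:=\sum_ic_it_i^e\ne0$. By (4) and Vandermonde, $\kappa\le e\le h-1$. Let $\nu$ be the first position at which $b$ is nonzero, and put $l=\lceil(\nu+he)/\kappa\rceil$. Then

$$
\nu\le\kappa l-he<\nu+\kappa .
$$

Consider the terms of $\Theta_l(a+tb)$ as polynomials in $t$.

* For $j<e$, the term has degree less than $e$.
* For $j>e$, the window ends before position $\nu$. So $b[l,j]=0$ and the term is constant.
* For $j=e$, the window contains position $\nu$, because $e\ge\kappa$. The term has degree $e$ and leading coefficient $\mathcal N_e(b[l,e])\ne0$.

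Therefore $\sum_ic_i\Theta_l(x_i)=\tau\,\mathcal N_e(b[l,e])\ne0$, a contradiction. ∎

## 5. The codes

The following is the Moore-matrix reduction of [GHJY, LX]. As in [GG], we continue the local Vandermonde matrix by $h$ further rows, so that the extension degree $R$ need not depend on $r$ or $\delta$.

**Lemma 12.** *Let $Q\ge r$ be a prime power, and let $q=Q^R$ with $R\ge h$. If $v_1,\dots,v_n\in F^m$ are $h$-independent, then for every $1\le\delta<r$ there is an $(nr,r,h,\delta)$ MR LRC over $L=\mathbb F_{q^m}$.*

*Proof.* Identify $F^m$ with $L$ as $F$-vector spaces. Choose distinct $a_1,\dots,a_r\in\mathbb F_Q$, and choose $\omega_0,\dots,\omega_{h-1}\in F$ linearly independent over $\mathbb F_Q$. Put $b_j=\sum_{k=0}^{h-1}a_j^{\delta+k}\omega_k\in F$ and

$$
A_i=A=\big(a_j^k\big)_{0\le k<\delta,\ j\in[r]},\qquad
G_i=\big((b_jv_i)^{Q^k}\big)_{0\le k<h,\ j\in[r]} .
$$

Any $\delta$ columns of $A$ are independent, by Vandermonde.

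Select columns $S_i\subseteq[r]$ in group $i$, with $|S_i|=\delta+h_i$, $h_i\ge0$ and $\sum_ih_i=h$. The space

$$
V_i=\{y\in\mathbb F_Q^r:\ \operatorname{supp}y\subseteq S_i,\ Ay=0\}
$$

has dimension $h_i$. Let $y_{i,1},\dots,y_{i,h_i}$ be a basis.

The $\mathbb F_Q$-linear map $b(y)=\sum_jy_jb_j$ is injective on $V_i$. Indeed, if $y\in V_i$ and $b(y)=0$, then $\sum_jy_ja_j^k=0$ for all $0\le k<\delta+h$. Since $|S_i|\le\delta+h$, this forces $y=0$.

Put $\alpha_{i,\nu}=b(y_{i,\nu})\,v_i\in L$. These $h$ elements involve at most $h$ of the $v_i$, and those $v_i$ are independent over $F$. By the injectivity just proved, the $\alpha_{i,\nu}$ are independent over $\mathbb F_Q$.

Now take a codeword over $L$ supported on the selected columns. By the local checks, its $i$-th block equals $\sum_\nu z_{i,\nu}y_{i,\nu}$ for some $z_{i,\nu}\in L$. The entries of $y_{i,\nu}$ lie in $\mathbb F_Q$, so the global checks become

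$$
\sum_{i,\nu}z_{i,\nu}\,\alpha_{i,\nu}^{Q^k}=0\qquad(0\le k<h).
$$

The Moore matrix of $h$ elements that are independent over $\mathbb F_Q$ is invertible. Hence all $z_{i,\nu}$ vanish, and the selected columns are independent. ∎

*Proof of Theorem 1.* Fix a prime $p=p(h,\varepsilon)$ from Proposition 10. Let $Q$ be the least power of $p$ with odd exponent such that $Q\ge r$. Then $Q\le p^2r$. Let $R$ be the odd member of $\{h,h+1\}$, and put $q=Q^R$.

Then $q$ is a power of $p$ with odd exponent, and $q^3\log q=O_{h,\varepsilon}(r^{3h+4})$. Proposition 10 and Lemma 12 give the stated bound on $\ell$.

If $r\le(\log N)^{1/(3h+5)}$, then $\exp(Cr^{3h+4})=N^{o(1)}$ for each fixed $\varepsilon$. Since $\varepsilon$ is arbitrary, field size $N^{\gamma_h+o(1)}$ suffices.

For fixed $h,r,\varepsilon$, the cap $X_0$ in Proposition 10 lies in a space of constant size and can be found by exhaustive search. All fields used have size polynomial in $N$, so they too can be constructed by exhaustive search. The remaining steps are explicit formulas. ∎

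*Proof of Theorem 2.* Choose a prime $Q$ with $\max\{r,h\}<Q\le2\max\{r,h\}$. Put $q=Q^h$ and $M=\lceil\log_qn\rceil$. Since $r\ge 2$, Proposition 11 and Lemma 12 give

$$
\ell\le q^{\beta_hM+O_h(1)}\le r^{O_h(1)}n^{\beta_h}.\qquad∎
$$

*Proof of Corollary 4.* Let $h\in\{5,7\}$ and $\varepsilon>0$. Apply Proposition 10 with $q=p\ge a$ to obtain $v_1,\dots,v_n\in\mathbb F_p^m$, and regard the alphabet as a subset $\Sigma\subseteq\mathbb F_p$.

Partition $\Sigma^n$ according to the value of $\sum_iy_iv_i$. By $h$-independence, each class has minimum distance at least $h+1$. The largest class has at least $a^n/p^m$ words, so its redundancy is at most $(\gamma_h+\varepsilon)\log_an+O_{a,\varepsilon}(1)$. As $\varepsilon$ is arbitrary, the corollary follows. ∎

## 6. Limitations

The results are asymptotic, and the constants in Theorem 1 are very large. Its fields have odd characteristic depending on $h$ and $\varepsilon$, so it gives nothing in characteristic $2$.

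The range of $r$ in Theorem 1 is narrower than that of [LX, Theorem 4.3(ii)], because Theorem 3 requires $M\ge k_0q^3$. For larger $r$, Theorem 2 improves the exponent only when $h\in\{5,7\}$. For $h\ge4$, a gap to the lower bound of [GGY] remains.
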